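\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defn}[equation]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Entropy gaps on hyperbolic manifolds with free fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the critical exponent of a discrete free group of isometries of real hyperbolic $n$-space is at most $(1-c)(n-1)$ for every $n\geq 4$, where $c>0$ is a universal constant. This solves the gap problem for Schottky groups in odd dimensions, and the gap has the largest possible order of growth in $n$. The corresponding bound holds in every rank one symmetric space of dimension at least four. We also obtain a uniform gap for all groups of small cohomological dimension. The proofs apply a counting inequality for cells to the mass function of a Patterson density. We conclude with applications to the Laplace spectrum, to surface groups and to $3$-manifold groups.
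\end{abstract}
\maketitle

\section{Introduction}
A \emph{Schottky manifold} is the quotient of real hyperbolic space $\bH^n$ by a convex co-compact free group $\Gamma$. Much of its geometry is governed by the critical exponent $\delta(\Gamma)$. By the work of Patterson \cite{Pa76} and Sullivan \cite{Su79,Su87}, this number is the Hausdorff dimension of the limit set, and it determines the bottom of the spectrum of the Laplacian. It is also the topological entropy of the geodesic flow. It never exceeds $n-1$, and the subject of this paper is how close to $n-1$ it can be.

In 1985, Phillips and Sarnak \cite{PS85} showed that for $n\geq4$ the exponents of \emph{classical} Schottky groups, those defined by round spheres, stay away from $n-1$. Doyle \cite{Do88} extended this to $n=3$. No such statement holds for all discrete free groups in low dimensions. A non-uniform lattice in $\bH^2$ is virtually free, and the fibre of a cusped fibred hyperbolic $3$-manifold gives a free group of exponent $2$. The \emph{gap problem} asks whether, for $n\geq4$, freeness alone keeps $\delta(\Gamma)$ away from $n-1$; see \cite{Ka08} and \cite{Bow15}.

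In 2015, Bowen \cite{Bow15} answered this positively for \emph{even} $n$. He showed that a sequence of counterexamples would contradict the non-vanishing of the middle $L^2$-Betti number of a lattice in $\bH^n$. The gap is obtained by compactness and depends on $n$. When $n$ is odd, all $L^2$-Betti numbers of lattices vanish. To our knowledge the problem has remained open for every odd $n\geq5$, even for Schottky manifolds.

One of our tools is a device also used by Rowlett, Su\'arez-Serrato and Tapie \cite[\S5]{RST11}, following Sullivan. The total mass of a conformal density is a positive function $\phi$ on the quotient, and estimates for Busemann functions pass to $\phi$ by integration. In \cite{RST11} this bounds the spectrum in terms of the entropy. Here it will bound the entropy itself. In \S2, we show that when $\delta(\Gamma)$ is large, a function of this kind is square integrable and loses little under averaging over spheres.

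Throughout, $X$ is a rank one symmetric space of non-compact type whose largest sectional curvature is $-1$, and $h(X)$ is its volume entropy. Thus $h(\bH^n)=n-1$. In \S3, we place a copy of a fixed cell complex at random in $\Gamma\backslash X$ and count the cells which land in a level set of $\phi$. This gives our first result, in which $\cd$ denotes cohomological dimension.

\begin{theorem}\label{th:cd}
For every integer $j\geq2$ there is $\eps_j>0$ with the following property. If $\dim X\geq 2j$ and $\Gamma$ is a discrete group of isometries of $X$ with $\cd\Gamma<j$, then
$$\delta(\Gamma)\leq h(X)-\eps_j.$$
\end{theorem}

The case $j=2$ solves the gap problem in all dimensions. For free groups much more is true. In \S4, we use binary codes to construct complexes with exponentially many faces along each edge, and we obtain the main theorem.

\begin{theorem}[Linear Gap Theorem]\label{th:free}
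There is a universal constant $c\in(0,\frac12]$ such that, whenever $\dim X\geq4$, every discrete free group $\Gamma$ of isometries of $X$ satisfies
$$\delta(\Gamma)\leq(1-c)\,h(X).$$
In particular, for every $n\geq4$, the limit set of a convex co-compact free group acting on $\bH^n$ has Hausdorff dimension at most $(1-c)(n-1)$.
\end{theorem}

The group need not be finitely generated or geometrically finite. The growth of the gap is new in even dimensions as well. It may be compared with Corlette's theorem \cite{Co90} for quaternionic hyperbolic spaces, which applies to all groups of infinite covolume but gives the constant gap $2$.

In \S5, we pass to a larger class of groups and to the bottom $\lambda_0$ of the spectrum. Recall that $\lambda_0(X)=h(X)^2/4$.

\begin{theorem}\label{th:spec}
Let $\dim X\geq4$, and let $\Gamma$ be a non-elementary torsion-free discrete group of isometries of $X$. Assume there is a chain $\Gamma_0\lhd\Gamma_1\lhd\dots\lhd\Gamma_k=\Gamma$ in which $\Gamma_0$ is free and every $\Gamma_{i+1}/\Gamma_i$ is amenable. Then
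$$\delta(\Gamma)\leq(1-c)\,h(X)\quad\mbox{and}\quad\lambda_0(\Gamma\backslash X)\geq c(1-c)\,h(X)^2.$$
Such a chain exists if $\Gamma$ embeds in the fundamental group of a complete hyperbolic manifold of finite volume and of dimension $2$ or $3$.
\end{theorem}

Several ingredients come from earlier work. The idea of setting $L^2$-Betti numbers against almost invariant sets is Bowen's. We apply it to an auxiliary discrete group which need not be a lattice; this is in the spirit of the restriction principle of Burger and Sarnak \cite{BS91}. The homotopy argument of \S3 is modelled on Gaboriau's treatment of $L^2$-Betti numbers of equivalence relations \cite{Ga02}. The complexes of \S4 are Bourdon's buildings \cite{Bou97}, and actions of polygons of finite groups on hyperbolic spaces were constructed by Kapovich \cite{Ka05}. We give a separate construction because we need the dimension to be logarithmic in the order of the finite groups.

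\section{Critical exponents and conformal densities}
The space $X$ is either the real, complex or quaternionic hyperbolic space of dimension $n\geq2$ over its field, or the Cayley plane, for which we set $n=2$. Its sectional curvatures lie in $[-4,-1]$, and $h=h(X)$ equals $n-1$, $2n$, $4n+2$ or $22$ respectively. In the first three cases $X$ contains a totally geodesic $\bH^n$ of curvature $-1$, whose isometry group is a closed subgroup of the isometry group $G$ of $X$. We fix $o\in X$ and denote its stabilizer in $G$ by $K$.

For $\xi\in\pa X$, let $\cB_\xi(x,y)$ be the Busemann function, that is, the limit of $d(x,p)-d(y,p)$ as $p\to\xi$. Let $A_rf(x)$ be the mean of $f$ over the sphere of radius $r$ about $x$. The harmonicity of the Poisson kernel and the asymptotics of spherical functions \cite[Ch.~IV]{He84} give
\begin{equation}\label{eq:spherical}
A_r\big(e^{-h\cB_\xi(\cdot,x)}\big)(x)=1,\qquad A_r\big(e^{-s\cB_\xi(\cdot,x)}\big)(x)\leq C_s\,e^{(s-h)r}\quad\mbox{for } s>h/2.
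\end{equation}

Let $\Gamma<G$ be discrete and torsion-free, and put $M=\Gamma\backslash X$. The \emph{critical exponent} $\delta=\delta(\Gamma)\leq h$ is the abscissa of convergence of $\sum_{\gamma\in\Gamma}e^{-sd(o,\gamma o)}$. We identify functions on $M$ with $\Gamma$-invariant functions on $X$. Norms and inner products of such functions are those of $L^2(M)$.

The space $Z=\Gamma\backslash G$ carries a measure $dz$ which is invariant under right translations. For $z=\Gamma g$ and $x\in X$, we write $zx\in M$ for the class of $gx$. Since $G$ is transitive on pairs of points at a given distance, we can normalize $dz$ so that, for all $x,y\in X$,
\begin{equation}\label{eq:frames}
\int_Zf(zx)\,dz=\int_Mf,\qquad\int_Zf(zx)f(zy)\,dz=\langle f,A_{d(x,y)}f\rangle.
\end{equation}

The mass function of a conformal density of dimension $\delta$ on $\pa X$ has the form
$$\phi(x)=\int_{\pa X}e^{-\delta\cB_\xi(x,o)}\,d\sigma_o(\xi).$$
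Two properties pass from the integrand to $\phi$. The function $\log\phi$ is $\delta$-Lipschitz, and by \eqref{eq:spherical} we have $A_r\phi\geq e^{-(h-\delta)r}\phi$. For Schottky manifolds with $\delta>h/2$, this is the function we need. In general it may fail to be square integrable, so we stop Patterson's construction before the limit.

\begin{prop}\label{prop:phi}
Assume $\delta>h/2$. Let $\eps>h-\delta$, and let $I\subset(0,\infty)$ be finite. Then there is a positive function $\phi\in L^2(M)$ such that
\begin{enumerate}
\item $\log\phi$ is $(h+1)$-Lipschitz;
\item $\langle\phi,A_r\phi\rangle\geq e^{-\eps r}\|\phi\|^2$ for all $r\in I$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $h/2<t<\delta<s<h+1$ and $\eps'$ with $h+s-2t<\eps'<\eps$. For $R>0$, set
$$k_R(u)=e^{-tu-(s-t)\max\{u-R,0\}},\qquad\phi_R(x)=\sum_{\gamma\in\Gamma}k_R\big(d(x,\gamma o)\big).$$
The series converges since $s>\delta$. The function $\log k_R$ is $s$-Lipschitz, hence so is $\log\phi_R$. This gives (1).

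We check that $\phi_R\in L^2(M)$. Fix $s'\in(\delta,s)$. Given $y\in X$, let $\xi$ be the end point of a ray from $o$ through $y$. Then $d(x,y)\geq d(o,y)+\cB_\xi(x,o)$ for all $x$. Spheres of radius $r$ have area $O(e^{hr})$, so by \eqref{eq:spherical}
$$\int_Xe^{-sd(x,o)}e^{-sd(x,y)}\,dx\leq e^{-s'd(o,y)}\int_Xe^{-sd(x,o)}e^{-s'\cB_\xi(x,o)}\,dx\leq Ce^{-s'd(o,y)}\int_0^\infty e^{(s'-s)r}dr.$$
Unfolding one factor of $\phi_R^2$, we find $\|\phi_R\|^2\leq C_R\sum_\gamma e^{-s'd(o,\gamma o)}<\infty$. On the other hand, $\phi_R(o)\to\infty$ as $R\to\infty$, because $t<\delta$. Together with (1), this shows that $\|\phi_R\|\to\infty$.

Now let $r\in I$, let $x\neq y$, and let $\xi$ be the end point of the ray from $x$ through $y$. For $x'$ at distance $r$ from $x$, put $\Delta=d(x',y)-d(x,y)\in[-r,r]$. Since $t\leq h$,
$$\frac{k_R(d(x',y))}{k_R(d(x,y))}\geq e^{-t\Delta-(s-t)r}\geq e^{-(h+s-2t)r}e^{-h\Delta}.$$
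As $d(x,y)\to\infty$, the difference $\Delta-\cB_\xi(x',x)$ tends to $0$. The convergence is uniform in $x'$, and by homogeneity it is uniform in $x$ and $\xi$. Averaging over $x'$ and using \eqref{eq:spherical}, we obtain a number $D$, independent of $R$, such that
$$A_r\big(k_R(d(\cdot,y))\big)(x)\geq e^{-\eps'r}k_R(d(x,y))\quad\mbox{for } r\in I \mbox{ and } d(x,y)>D.$$
Let $\psi(x)$ be the number of $\gamma\in\Gamma$ with $d(x,\gamma o)\leq D$. This function is bounded and has compact support in $M$. Since $k_R\leq1$, we have $A_r\phi_R\geq e^{-\eps'r}(\phi_R-\psi)$, and therefore
$$\langle\phi_R,A_r\phi_R\rangle\geq e^{-\eps'r}\big(\|\phi_R\|^2-\|\psi\|\,\|\phi_R\|\big).$$
Thus $\phi=\phi_R$ satisfies (2) for large $R$.
\end{proof}

\section{Cohomological dimension and counting estimates}
We now bring in a second discrete subgroup $\Lambda<G$, which acts on $Z$ on the right. No relation between $\Lambda$ and $\Gamma$ is assumed.

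\begin{defn}
A \emph{$\Lambda$-complex} is a contractible regular cell complex $Y$ on which $\Lambda$ acts freely and co-compactly by permuting cells, together with a point $x_\sigma\in X$ for each cell $\sigma$, such that $x_{\lambda\sigma}=\lambda x_\sigma$ for all $\lambda\in\Lambda$.
\end{defn}

Let $Y_k$ be the set of $k$-cells, oriented $\Lambda$-invariantly, and let $\bar Y_k$ be a set of representatives of the finitely many orbits. We write $\tau<\sigma$ when $\tau$ is a face of $\sigma$ of codimension one. This relation makes the set of cells a connected graph of bounded valence, in which we measure distances between cells. Let $C_*(Y)$ be the complex of finite integral chains.

The boundary map $\pa$ extends to bounded operators between the spaces $\ell^2(Y_k)$. Let $P_k$ be the orthogonal projection of $\ell^2(Y_k)$ onto the closure of $\pa\,\ell^2(Y_{k+1})$, and put
$$b(\sigma)=\|P_k\sigma\|^2\in[0,1],\qquad\sigma\in Y_k.$$
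The sum of $b$ over $\bar Y_k$ is the von Neumann dimension of the range of $P_k$. Hence the $j$-th $L^2$-Betti number of $\Lambda$ is given by (see \cite[Ch.~1]{Lu02})
\begin{equation}\label{eq:betti}
\beta_j(\Lambda)=\sum_{\sigma\in\bar Y_j}(1-b(\sigma))-\sum_{\tau\in\bar Y_{j-1}}b(\tau).
\end{equation}

The following lemma is the only place where the algebraic structure of $\Gamma$ is used.

\begin{lemma}\label{lem:homotopy}
Assume $\cd\Gamma<j$, where $j\geq2$, and let $Y$ be a $\Lambda$-complex. There are homomorphisms $H_z:C_*(Y)\to C_{*+1}(Y)$, depending measurably on $z\in Z$, such that
$$H_{z\lambda}=\lambda^{-1}H_z\lambda\quad\mbox{for }\lambda\in\Lambda,\qquad\pa H_z+H_z\pa=\mathrm{id}\quad\mbox{on } C_j(Y).$$
\end{lemma}

\begin{proof}
There is a resolution $D_*$ of $\Z$ by countable free $\Z\Gamma$-modules with $D_k=0$ for $k\geq j$; see \cite[VIII.2]{Br82}. For a free group, one can take the chain complex of a Cayley tree. We first construct augmentation-preserving chain maps $u_g:C_*(Y)\to D_*$ and $v_g:D_*\to C_*(Y)$, measurable in $g\in G$, with
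\begin{equation}\label{eq:equiv}
u_{\gamma g\lambda}=\gamma u_g\lambda,\qquad v_{\gamma g\lambda}=\lambda^{-1}v_g\gamma^{-1}\qquad(\gamma\in\Gamma,\ \lambda\in\Lambda).
\end{equation}

Enumerate the countable groups $D_k$ and $C_k(Y)$, and argue by induction on $k$. For $\sigma\in\bar Y_k$ and $g$ in a Borel fundamental domain for the left action of $\Gamma$, let $u_g\sigma$ be the first element of $D_k$ whose boundary is $u_g\pa\sigma$. (For $k=0$, take the first element of augmentation $1$.) It exists because $D_*$ is a resolution. Every element of $G\times Y_k$ is uniquely of the form $(\gamma g\lambda,\lambda^{-1}\sigma)$ with $(g,\sigma)$ as above, so \eqref{eq:equiv} extends the definition to all pairs.

The maps $v_g$ are constructed in the same way. One uses a $\Z\Gamma$-basis of $D_k$, the contractibility of $Y$, and a Borel fundamental domain for the right action of $\Lambda$ on $G$. The latter exists because $\Lambda$ is discrete.

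By \eqref{eq:equiv}, the chain map $f_z=v_gu_g$ depends only on $z=\Gamma g$, and $f_{z\lambda}=\lambda^{-1}f_z\lambda$. It vanishes in degree $j$, since $D_j=0$. Again by induction on $k$, for $\sigma\in\bar Y_k$ and $z\in Z$, let $H_z\sigma$ be the first $(k+1)$-chain whose boundary is the cycle
$$\sigma-f_z\sigma-H_z\pa\sigma.$$
For $k=0$ the last term is absent and the augmentation is zero. Extend $H_z$ to all cells by equivariance. Then $\pa H_z+H_z\pa=\mathrm{id}-f_z$, which proves the lemma.
\end{proof}

We have no control of the size of $H_z$. The next estimate is nevertheless uniform in $\Gamma$, because it only compares dimensions.

\begin{prop}[Counting estimate]\label{prop:count}
Assume $\cd\Gamma<j$, where $j\geq2$, and let $Y$ be a $\Lambda$-complex. Then every Borel function $F\geq0$ on $M$ satisfies
$$\sum_{\sigma\in\bar Y_j}(1-b(\sigma))\int_Z\min_{\tau<\sigma}F(zx_\tau)\,dz\ \leq\ \sum_{\tau\in\bar Y_{j-1}}b(\tau)\int_MF.$$
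\end{prop}

\begin{proof}
By integrating over the sets $\{F>t\}$, we may assume that $F$ is the indicator function of a set $S\subset M$. For $z\in Z$, let $\cA_z$ be the set of $\sigma\in Y_j$ such that $zx_\tau\in S$ for all $\tau<\sigma$.

Call a cell $\sigma$ \emph{$R$-tame} for $z$ if $H_z\sigma$ is supported within distance $R$ of $\sigma$ and has coefficients in $[-R,R]$. Let $\cA_z^R$ be the set of $\sigma\in\cA_z$ such that $\sigma$ and all $\tau<\sigma$ are $R$-tame. These sets increase to $\cA_z$ as $R\to\infty$, and $\cA^R_{z\lambda}=\lambda^{-1}\cA_z^R$.

Since the valence is bounded, $H_z$ extends to a bounded operator on the $\ell^2$ chains supported on $R$-tame cells. The identity $w=\pa H_zw+H_z\pa w$ therefore holds for all $w\in\ell^2(\cA_z^R)$. In particular,
\begin{equation}\label{eq:cycles}
\{w\in\ell^2(\cA_z^R):\pa w=0\}\ \subset\ \mathrm{range}(P_j).
\end{equation}

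Let $T_z:\ell^2(Y_j)\to\ell^2(Y_{j-1})$ be restriction to $\cA_z^R$ followed by $\pa$. Let $U_z$ be the partial isometry in its polar decomposition. It is the strong limit of $T_z(T_z^*T_z+\eta)^{-1/2}$ as $\eta\downarrow0$. Hence it is measurable in $z$, and $U_{z\lambda}=\lambda^{-1}U_z\lambda$.

The operator $U_z^*U_z$ projects onto the orthogonal complement of $\ker T_z$. By \eqref{eq:cycles},
$$\|U_z\sigma\|^2\geq1-b(\sigma)\quad\mbox{for }\sigma\in\cA_z^R.$$
The operator $U_zU_z^*$ projects onto the closure of the range of $T_z$. This space lies in the range of $P_{j-1}$, and its elements are supported on the cells $\tau$ with $zx_\tau\in S$. Hence
$$\|U_z^*\tau\|^2\leq b(\tau)\,F(zx_\tau)\quad\mbox{for }\tau\in Y_{j-1}.$$

Finally, $\langle U_z\sigma,\lambda\tau\rangle=\langle U_{z\lambda}\lambda^{-1}\sigma,\tau\rangle$, and $dz$ is $\Lambda$-invariant. Summing the squares over $\sigma\in\bar Y_j$, $\tau\in\bar Y_{j-1}$ and $\lambda\in\Lambda$, and integrating, we get the mass transport identity
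$$\sum_{\sigma\in\bar Y_j}\int_Z\|U_z\sigma\|^2\,dz=\sum_{\tau\in\bar Y_{j-1}}\int_Z\|U_z^*\tau\|^2\,dz.$$
By the two inequalities above and \eqref{eq:frames}, it follows that
$$\sum_{\sigma\in\bar Y_j}(1-b(\sigma))\int_{\{z\,:\,\sigma\in\cA_z^R\}}dz\ \leq\ \sum_{\tau\in\bar Y_{j-1}}b(\tau)\vol(S).$$
We conclude by letting $R\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:cd}}
We use two theorems of Borel \cite{Bor63,Bor85}. A rank one symmetric space of even dimension $2k$ admits a torsion-free co-compact lattice, and the $k$-th $L^2$-Betti number of such a lattice is positive.

If $n\geq2j$, let $X'$ be a totally geodesic $\bH^{2j}$ in $X$, and put $k=j$. Otherwise $X$ is one of finitely many spaces which are not real hyperbolic, and its dimension is even. In that case let $X'=X$ and $k=\frac12\dim X\geq j$. For each of the finitely many isometry types of $X'$, we fix once and for all:
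\begin{itemize}
\item a torsion-free co-compact lattice $\Lambda$ of $X'$, viewed as a discrete subgroup of $G$;
\item the lift $Y$ to $X'$ of a triangulation of $\Lambda\backslash X'$;
\item an equivariant choice of points $x_\sigma\in\sigma$.
\end{itemize}
Let $Q$ be the number of pairs $(\sigma,\tau)$ with $\sigma\in\bar Y_k$ and $\tau<\sigma$. Let $r_0>0$ bound $d(x_\sigma,x_\tau)$ for all these pairs.

Let $\Gamma$ be as in the statement; it is torsion-free, and $\cd\Gamma<k$. If $\delta\leq h/2$, then $h-\delta\geq1$, because $h\geq3$. Otherwise, take $\eps>h-\delta$, and let $\phi$ be given by Proposition \ref{prop:phi} for the finitely many non-zero distances $r=d(x_\sigma,x_\tau)$. By Cauchy--Schwarz and \eqref{eq:frames},
$$\int_Z\big|\phi(zx_\sigma)^2-\phi(zx_\tau)^2\big|\,dz\leq2\|\phi\|\big(2\|\phi\|^2-2\langle\phi,A_r\phi\rangle\big)^{1/2}\leq2\sqrt{2\eps r_0}\,\|\phi\|^2.$$
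We apply Proposition \ref{prop:count} in degree $k$ to $F=\phi^2$, using
$$\min_{\tau<\sigma}F(zx_\tau)\geq F(zx_\sigma)-\sum_{\tau<\sigma}|F(zx_\sigma)-F(zx_\tau)|.$$
By \eqref{eq:betti}, this gives $\beta_k(\Lambda)\leq2Q\sqrt{2\eps r_0}$. Letting $\eps$ decrease to $h-\delta$, we obtain
$$h-\delta\geq\frac{\beta_k(\Lambda)^2}{8Q^2r_0}.$$
For fixed $j$, the right-hand side takes finitely many values, all positive.
\qed

\section{Polygons of finite groups and the linear gap}
The proof above works when almost every cell lands in the level set of $\phi$. To reach a gap proportional to $h$, we must allow all but an exponentially small fraction of the cells to miss it. We therefore need a $2$-complex whose faces have bounded size and are exponentially more numerous than its edges. The branching comes from the Gilbert--Varshamov bound.

\begin{lemma}\label{lem:code}
For every $m\geq1$ there is a subgroup $E<\{\pm1\}^m$ of order at least $e^{m/50}$ in which every non-trivial element has at least $2m/5$ coordinates equal to $-1$.
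\end{lemma}

\begin{proof}
Let $E$ be maximal among the subgroups with the second property. Then every element of $\{\pm1\}^m$ differs from some element of $E$ in fewer than $2m/5$ coordinates. By Hoeffding's inequality, each element of $E$ accounts in this way for at most $2^me^{-m/50}$ elements.
\end{proof}

Fix $n\geq2$ and put $m=\lfloor(n-2)/12\rfloor+1$. Then $12(m-1)\leq n-2$, and the group $E$ of the lemma has order
\begin{equation}\label{eq:q}
q\geq e^{(n-1)/600}.
\end{equation}
Take copies $E_i$ of $E$, indexed by $i\in\Z/12\Z$. Let $\hat\Lambda$ be the quotient of their free product by the relations that $E_i$ commutes with $E_{i+1}$ for all $i$. Define $\rho>0$ by $\tanh^2\rho=\sqrt3/2$. We note that $\rho<2$ and $\sinh\rho\cosh\rho<7$.

\begin{prop}\label{prop:polygon}
The group $\hat\Lambda$ acts faithfully and discretely on $\bH^n$ by isometries, in such a way that each $E_i$ fixes a point $y_i$ at distance $\rho$ from a common point $o$.
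\end{prop}

\begin{proof}
We use the hyperboloid model in $\R^{n,1}=\R^{2,1}\oplus\R^{n-2}$, with the time coordinate written first. In $\R^{2,1}$, let $o=(1,0,0)$ and
$$\nu_i=\Big(\sinh\rho,\ \cosh\rho\cos\frac{\pi i}6,\ \cosh\rho\sin\frac{\pi i}6\Big).$$
These are the outer unit normals of a regular right-angled $12$-gon. Indeed, for $l\notin\{i-1,i,i+1\}$, a direct computation gives
\begin{equation}\label{eq:gram}
\langle\nu_i,\nu_i\rangle=1,\quad\langle o,\nu_i\rangle=-\sinh\rho,\quad\langle\nu_i,\nu_{i+1}\rangle=0,\quad\langle\nu_i,\nu_l\rangle\leq-1-\sqrt3.
\end{equation}

Choose twelve mutually orthogonal subspaces $W_i\subset\R^{n-2}$ of dimension $m-1$. Identify $V_i=\R\nu_i\oplus W_i$ isometrically with $\R^m$, so that $\nu_i=m^{-1/2}(1,\dots,1)$. Let $E_i$ act on $V_i$ by sign changes, and trivially on $V_i^\perp$. It fixes the point
$$y_i=\frac{o+(\sinh\rho)\,\nu_i}{\cosh\rho}\in V_i^\perp,$$
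which lies at distance $\rho$ from $o$. Since $V_i\perp V_{i+1}$, the groups $E_i$ and $E_{i+1}$ commute. We thus obtain an action of $\hat\Lambda$ on $\bH^n$, and we show that it is faithful and discrete by a ping-pong argument.

For $e\in E_i\setminus\{1\}$, we have $eo-o=\sinh\rho\,(\nu_i-e\nu_i)$. The unit vector in this direction has the form
$$\omega_e=a_e\nu_i+w_e,\qquad w_e\in W_i,\quad a_e\geq\sqrt{2/5},$$
where $a_e^2$ is the proportion of coordinates of $e$ equal to $-1$. The points closer to $eo$ than to $o$ form the half-space $\{\langle x,\omega_e\rangle>0\}$. Let $\Omega_i$ be the union of these half-spaces over $e\in E_i\setminus\{1\}$. We need three facts.
\begin{enumerate}
\item \emph{If $x\notin\overline{\Omega}_i$ and $e\in E_i\setminus\{1\}$, then $ex\in\Omega_i$.} Indeed, $d(ex,eo)=d(x,o)<d(x,e^{-1}o)=d(ex,o)$.
\item \emph{The groups $E_{i\pm1}$ preserve $\Omega_i$.} They fix $V_i$ pointwise, and $V_i$ contains the vectors $\omega_e$.
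\item \emph{If $l\notin\{i-1,i,i+1\}$, then $\overline{\Omega}_i\cap\overline{\Omega}_l=\emptyset$.} For non-trivial $e\in E_i$ and $e'\in E_l$, \eqref{eq:gram} gives
$$\langle\omega_e,\omega_{e'}\rangle=a_ea_{e'}\langle\nu_i,\nu_l\rangle\leq-\tfrac25(1+\sqrt3)<-1.$$
So $\omega_e+\omega_{e'}$ is timelike. Its product with $o$ is negative, hence so is its product with every point of $\bH^n$. The two closed half-spaces are therefore disjoint.
\end{enumerate}

Let $\Omega$ be the complement of $\bigcup_i\overline{\Omega}_i$, which is an open neighbourhood of $o$. Write a non-trivial $\lambda\in\hat\Lambda$ as a word $e_1\cdots e_k$ of minimal length, with $e_a\in E_{i_a}$. We claim that $\lambda\Omega\subset\Omega_{i_1}$.

For $k=1$ this is (1). For $k\geq2$, minimality gives $i_1\neq i_2$, and we argue by induction. If $i_2\neq i_1\pm1$, then $e_2\cdots e_k\Omega\subset\Omega_{i_2}$, and we apply (3) and (1). If $i_2=i_1\pm1$, then $\lambda=e_2e_1e_3\cdots e_k$. The word $e_1e_3\cdots e_k$ is minimal, so it maps $\Omega$ into $\Omega_{i_1}$, and we apply (2).

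It follows that $\lambda\Omega\cap\Omega=\emptyset$ for all $\lambda\neq1$, which proves the proposition.
\end{proof}

Unless $X$ is the Cayley plane, we now regard $\hat\Lambda$ as a discrete subgroup of $G$, and $o,y_1,\dots,y_{12}$ as points of $X$.

\begin{cor}\label{cor:twelve}
Assume that $X$ is not the Cayley plane, and let $\Gamma<G$ be discrete and free. Then every Borel function $F\geq0$ on $M$ satisfies
$$\int_Z\min_{1\leq i\leq12}F(zy_i)\,dz\leq\frac{12}q\int_MF.$$
\end{cor}

\begin{proof}
Let $Y$ be the Bourdon building of $\hat\Lambda$. It is a $2$-complex made of right-angled $12$-gons. Its faces are the elements $\lambda\in\hat\Lambda$, its edges are the cosets $\lambda E_i$, and its vertices are the cosets $\lambda(E_i\times E_{i+1})$, with incidence given by inclusion. This complex is $\mathrm{CAT}(-1)$, hence contractible; see \cite{Bou97} or \cite[II.12]{BH99}.

Let $\Lambda$ be the kernel of the projection $\hat\Lambda\to\prod_iE_i$. The cell stabilizers inject into this product, so $\Lambda$ acts freely on $Y$. It has $q^{12}$ orbits of faces and $12q^{11}$ orbits of edges. To the edge $\lambda E_i$ we assign the point $\lambda y_i$, and to the other cells we assign points in any $\Lambda$-equivariant way.

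We apply Proposition \ref{prop:count} with $j=2$. Since $Y$ has no $3$-cells, $b=0$ on faces, while $b\leq1$ on edges. By the invariance of $dz$, every orbit of faces contributes the integral in the statement. Dividing by $q^{12}$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{th:free}}
For each $n_0$, there are finitely many spaces $X$ with $n<n_0$, and Theorem \ref{th:cd} with $j=2$ covers those of dimension at least four. We may therefore assume that $n$ is larger than an absolute constant. We may also assume that $\delta>h/2$. Take $\eps>h-\delta$, and let $\phi$ be given by Proposition \ref{prop:phi} for $I=\{\rho\}$.

Corollary \ref{cor:twelve} bounds the typical value of $\phi$ on spheres of radius $\rho$ from above, whereas Proposition \ref{prop:phi} bounds its mean from below. We compare the two by concentration of measure. L\'evy's inequality \cite[Ch.~2]{Le01} states that if $f$ is $L$-Lipschitz on the unit sphere of $\R^d$, with median $m_f$, then each of the sets $\{f>m_f+Lt\}$ and $\{f<m_f-Lt\}$ has normalized measure at most $e^{-(d-2)t^2/2}$.

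For $x\in X$, we apply this to $f(v)=\log\phi(\exp_x\rho v)$ on the unit sphere of $T_xX$. Here $d=\dim X\geq n$. Since the curvature is at least $-4$, the function $f$ has Lipschitz constant at most
$$(h+1)\sinh\rho\cosh\rho\leq7(4n+3)\leq L:=30n.$$
Let $\mu(x)$ be the smallest median of $\phi$ on the sphere of radius $\rho$ about $x$. This defines a Borel function on $M$.

Define $t_0>0$ by $e^{-(n-2)t_0^2/2}=1/24$. If $k\in K$ is chosen according to Haar measure, each point $ky_i$ is uniformly distributed on the sphere of radius $\rho$ about $o$. So for every $z\in Z$, with probability at least $1/2$, all twelve values $\phi(zky_i)$ are at least $e^{-Lt_0}\mu(zo)$. Since $dz$ is $K$-invariant, Corollary \ref{cor:twelve} for $F=\phi^2$ gives
\begin{equation}\label{eq:median}
\tfrac12e^{-2Lt_0}\|\mu\|^2\leq\frac{12}q\|\phi\|^2.
\end{equation}

Next, let $t>0$, and split the sphere about $x$ according to whether $\phi\leq e^{Lt}\mu(x)$ or not. Applying Cauchy--Schwarz on the second part, we get
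$$A_\rho\phi\leq e^{Lt}\mu+e^{-(n-2)t^2/4}\big(A_\rho(\phi^2)\big)^{1/2}.$$
The function $A_\rho(\phi^2)$ has integral $\|\phi\|^2$ over $M$. Taking the inner product with $\phi$, and using Proposition \ref{prop:phi} and \eqref{eq:median}, we obtain
$$e^{-\eps\rho}\leq\sqrt{24/q}\;e^{L(t+t_0)}+e^{-(n-2)t^2/4}.$$

Choose $t=10^{-5}$. Then $Lt=3\cdot10^{-4}n$ and $Lt_0=O(\sqrt n)$, while $q^{-1/2}\leq e^{-(n-1)/1200}$ by \eqref{eq:q}. For $n$ larger than an absolute constant, the right-hand side is therefore at most $\exp(-2\cdot10^{-11}n)$. Since $\rho<2$ and $h\leq10n$, it follows that
$$\eps\geq10^{-11}n\geq10^{-12}h.$$
Letting $\eps$ decrease to $h-\delta$ proves the inequality. The statement on limit sets follows because, for convex co-compact groups acting on $\bH^n$, their Hausdorff dimension equals $\delta$ \cite{Su79}.
\qed

\section{Consequences for the Laplace spectrum}
We recall two results. The first is due to Sullivan \cite{Su87} in the real case and to Corlette \cite{Co90} in general.

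\begin{theorem}[Sullivan, Corlette]\label{th:SC}
Let $\Gamma<G$ be discrete and torsion-free. Then $\lambda_0(\Gamma\backslash X)=\delta(h-\delta)$ if $\delta\geq h/2$, and $\lambda_0(\Gamma\backslash X)=h^2/4$ otherwise.
\end{theorem}

The second is proved in \cite{Ro05}.

\begin{theorem}[Roblin]\label{th:Rob}
Let $\Gamma'$ be a non-elementary normal subgroup of a discrete group $\Gamma<G$. Then $\delta(\Gamma')\geq\delta(\Gamma)/2$. If $\Gamma/\Gamma'$ is amenable, then $\delta(\Gamma')=\delta(\Gamma)$.
\end{theorem}

\subsection*{Proof of Theorem \ref{th:spec}}
A discrete subgroup of $G$ is elementary if and only if it is amenable. Since $\Gamma$ is non-elementary and the successive quotients are amenable, every $\Gamma_i$ is non-elementary. Theorems \ref{th:Rob} and \ref{th:free} give $\delta(\Gamma)=\delta(\Gamma_0)\leq(1-c)h$. The bound on $\lambda_0$ then follows from Theorem \ref{th:SC}, because $c\leq1/2$.

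The existence of a chain as in the statement passes to subgroups, by intersection. The fundamental group of a hyperbolic surface of finite area is either free, or has a free commutator subgroup. A complete hyperbolic $3$-manifold of finite volume has a finite normal cover which fibres over the circle, by the theorems of Agol \cite{Ag13} and Wise \cite{Wi21}. The fundamental group of the fibre is a free group or a closed surface group, and it is normal with quotient $\Z$. This gives the required chains.
\qed

\subsection{Concluding Remarks}
The constant in Theorem \ref{th:free} cannot exceed $1/2$ for any $X$. Indeed, a co-compact lattice contains a non-trivial free normal subgroup \cite{De96}, and by Theorem \ref{th:Rob} its exponent is at least $h/2$. Our value of $c$ is very small, and we have not determined the best one. We do not know whether it tends to $1/2$ as the dimension grows. Nor do we know whether the gap in Theorem \ref{th:cd} grows linearly with $h(X)$ when $j\geq3$.

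\medskip

It is natural to ask for a version of Theorem \ref{th:free} on the convex co-compact manifolds of pinched negative curvature studied in \cite{RST11}. Conformal densities are available there. What is missing is the action of $G$ on $Z$, which we used to move a fixed complex around the manifold while preserving volume.

\begin{thebibliography}{RST11}

\bibitem[Ag13]{Ag13} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math., 18 (2013), 1045--1087.

\bibitem[Bor63]{Bor63} A. Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology, 2 (1963), 111--122.

\bibitem[Bor85]{Bor85} A. Borel, \emph{The $L^2$-cohomology of negatively curved Riemannian symmetric spaces}, Ann. Acad. Sci. Fenn. Ser. A I Math., 10 (1985), 95--105.

\bibitem[Bou97]{Bou97} M. Bourdon, \emph{Immeubles hyperboliques, dimension conforme et rigidit\'e de Mostow}, Geom. Funct. Anal., 7 (1997), 245--268.

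\bibitem[Bow15]{Bow15} L. Bowen, \emph{Cheeger constants and $L^2$-Betti numbers}, Duke Math. J., 164 (2015), 569--615.

\bibitem[B-H99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Grund. Math. Wiss. 319, Springer-Verlag (1999).

\bibitem[Br82]{Br82} K. Brown, \emph{Cohomology of groups}, Grad. Texts in Math. 87, Springer-Verlag (1982).

\bibitem[B-S91]{BS91} M. Burger and P. Sarnak, \emph{Ramanujan duals II}, Invent. Math., 106 (1991), 1--11.

\bibitem[Co90]{Co90} K. Corlette, \emph{Hausdorff dimensions of limit sets I}, Invent. Math., 102 (1990), 521--541.

\bibitem[De96]{De96} T. Delzant, \emph{Sous-groupes distingu\'es et quotients des groupes hyperboliques}, Duke Math. J., 83 (1996), 661--682.

\bibitem[Do88]{Do88} P. Doyle, \emph{On the bass note of a Schottky group}, Acta Math., 160 (1988), 249--284.

\bibitem[Ga02]{Ga02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. Inst. Hautes \'Etudes Sci., 95 (2002), 93--150.

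\bibitem[He84]{He84} S. Helgason, \emph{Groups and geometric analysis}, Academic Press (1984).

\bibitem[Ka05]{Ka05} M. Kapovich, \emph{Representations of polygons of finite groups}, Geom. Topol., 9 (2005), 1915--1951.

\bibitem[Ka08]{Ka08} M. Kapovich, \emph{Kleinian groups in higher dimensions}, in Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkh\"auser (2008), 487--564.

\bibitem[Le01]{Le01} M. Ledoux, \emph{The concentration of measure phenomenon}, Math. Surveys Monogr. 89, Amer. Math. Soc. (2001).

\bibitem[Lu02]{Lu02} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer-Verlag (2002).

\bibitem[Pa76]{Pa76} S. J. Patterson, \emph{The limit set of a Fuchsian group}, Acta Math., 136 (1976), 241--273.

\bibitem[P-S85]{PS85} R. Phillips and P. Sarnak, \emph{The Laplacian for domains in hyperbolic space and limit sets of Kleinian groups}, Acta Math., 155 (1985), 173--241.

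\bibitem[Ro05]{Ro05} T. Roblin, \emph{Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative}, Israel J. Math., 147 (2005), 333--357.

\bibitem[RST11]{RST11} J. Rowlett, P. Su\'arez-Serrato and S. Tapie, \emph{Dynamics and zeta functions on conformally compact manifolds}, arXiv preprint (June 2011).

\bibitem[Su79]{Su79} D. Sullivan, \emph{The density at infinity of a discrete group of hyperbolic motions}, Publ. Math. Inst. Hautes \'Etudes Sci., 50 (1979), 171--202.

\bibitem[Su87]{Su87} D. Sullivan, \emph{Related aspects of positivity in Riemannian geometry}, J. Differential Geom., 25 (1987), 327--351.

\bibitem[Wi21]{Wi21} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. 209, Princeton Univ. Press (2021).

\end{thebibliography}
\end{document}
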